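\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\GG}{\mathbb G}
\newcommand{\V}{\mathcal V}
\newcommand{\A}{\mathcal A}
\newcommand{\kk}{\mathfrak k}
\newcommand{\qq}{\mathfrak q}
\newcommand{\fa}{\mathfrak a}
\newcommand{\g}{\mathbf g}
\newcommand{\bb}{\mathbf b}
\newcommand{\ii}{\mathrm i}
\newcommand{\dd}{\mathrm d}
\newcommand{\HS}{\mathrm{HS}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wh}{\widehat}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\dv}{div}

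\title{GOE statistics and nonergodic eigenvectors in the tails\\ of critical Erd\H{o}s--R\'enyi graphs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study the adjacency matrix of the Erd\H{o}s--R\'enyi graph with expected degree $b\log N$ at energies outside the semicircle, where the eigenvectors live on a vanishing fraction of the vertices. The extreme edge of this region is known to be localized, with Poisson statistics. We prove that at every energy with $N^{\mu+o(1)}$ eigenvalues above it, where $\mu>1/2$, the empirical gap statistics are those of the Gaussian Orthogonal Ensemble. Moreover, almost all of the corresponding eigenvectors are spread over at least $N^{2\mu-1-o(1)}$ vertices. This establishes the nonergodic extended phase with Wigner--Dyson statistics predicted by Tarzia. The proof rests on an approximate Gaussian integration by parts formula for the resolvent restricted to the vertices of large degree.
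\end{abstract}

\section{Introduction}

\subsection{Overview}

Our subject is the local eigenvalue statistics of the critical Erd\H{o}s--R\'enyi graph outside the support of the semicircle law. Let $\GG$ be the graph on $[N]=\{1,\dots,N\}$ in which each edge is present independently with probability $d/N$. Let $A$ be its adjacency matrix and put $H=A/\sqrt d$. Throughout, $d=b\log N$ with $b>0$ fixed.

For $b<b_*=1/(\log 4-1)$, a vertex of degree $\alpha d$ with $\alpha>2$ produces eigenvalues near $\pm\Lambda(\alpha)$, where $\Lambda(\alpha)=\alpha/\sqrt{\alpha-1}$ \cite{ADK19,TY}. Alt, Ducatez, and Knowles showed in \cite{ADK20} that the eigenvectors inside $(-2,2)$ and away from $0$ are completely delocalized, while those outside $[-2,2]$ concentrate near the vertices of large degree, which we call \emph{hubs}. They named the latter region the semilocalized phase. In \cite{ADK21} they proved that at its extreme edge the eigenvalues have Poisson statistics and each eigenvector is localized at one hub. Hiesmayr and McKenzie \cite{HM} obtained an analogue for constant $d$. Localization was extended in \cite{ADK24} to the top $N^\mu$ eigenvectors for $\mu<1/24$.

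At the other end, the statistics of the Gaussian Orthogonal Ensemble (GOE) were established in the bulk for $d\ge N^c$ in \cite{HLY}, and recently for $d\ge(\log N)^{2+c}$ by Henheik and Knowles \cite{HK}. See \cite{BH,HHW} for random regular graphs. In all of these results the eigenvectors are spread over the whole graph.

A main motivation of \cite{ADK21} is the expected dichotomy for disordered systems: localized eigenvectors with Poisson statistics, or delocalized eigenvectors with random matrix statistics. The works above leave open where most of the semilocalized phase belongs. Tarzia \cite{T} predicted, from approximate calculations and numerics, that part of it belongs to neither side. If there are $N^\mu$ hubs at a given energy, then the level spacing is about $N^{-\mu}$, while the tunnelling amplitude between two typical hubs is about $N^{-1/2}$. For $\mu>1/2$, an eigenvector should therefore hybridize about $N^{2\mu-1}$ hubs, and the eigenvalues should repel as in the GOE, although the eigenvector occupies a vanishing fraction of the graph. Such a phase is called \emph{nonergodic extended}.

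In this paper we prove GOE statistics for all $\mu>1/2$, together with the predicted lower bound on the spread of the eigenvectors. Combined with \cite{ADK21}, this shows that Poisson and GOE statistics both occur within the semilocalized phase of one graph.

The standard example of a nonergodic extended phase is the Rosenzweig--Porter model, a diagonal matrix plus a small GOE \cite{KKCA,SW,LSY}. There the Gaussian component is part of the definition. For L\'evy matrices, Aggarwal, Lopatto, and Yau \cite{ALY} extract one from the small matrix entries. In our setting all nonzero entries are equal. The effective couplings between hubs are dependent and heavy-tailed, and a single edge can move a hub through polynomially many level spacings. We construct from the edges far from the hubs a matrix $S$ that satisfies Gaussian integration by parts on the space of hubs. A sum rule shows that $S$ is locally a multiple of the identity. This gives the loop equations which, by a theorem of Bourgade and Huang \cite{BH}, characterize the $\mathrm{Sine}_1$ process. The strategy of verifying these equations by a discrete integration by parts comes from \cite{BH,HK,HHW}.

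\paragraph{Conventions.}
We write $X\lesssim Y$ for $X\le CY$. An event has \emph{very high probability} if, for every fixed $D$, it has probability at least $1-N^{-D}$ for large $N$; implicit constants may depend on $D$ and on all fixed parameters. All our random variables are bounded by a power of $N$, so we ignore the complements of such events inside expectations.

\subsection{Results}

Fix an energy $E_*>2$, let $\alpha_*>2$ solve $\Lambda(\alpha_*)=E_*$, and set
\[
\mu=1-b(\alpha_*\log\alpha_*-\alpha_*+1).
\]
Let $\lambda_1\ge\lambda_2\ge\cdots$ be the eigenvalues of $H$, with orthonormal eigenvectors $\psi_i$ and gaps $g_i=\lambda_i-\lambda_{i+1}$. Let $\mathcal N$ be the number of eigenvalues larger than $E_*$. For $\mu>0$, with probability $1-o(1)$ we have $\mathcal N=N^{\mu+o(1)}$, and almost all of these eigenvalues are $E_*+o(1)$ \cite{ADK20}. The condition $\mu>1/2$ holds on a nonempty interval of energies exactly when $b<b_*/2$.

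Denote by $\gamma_0,\gamma_1,\dots$ the consecutive gaps of the $\mathrm{Sine}_1$ process, the bulk limit of the GOE, seen from a typical point (that is, under its Palm measure). We state our main result for ratios of gaps, which need no unfolding.

\begin{theorem}[GOE statistics]\label{thm:goe}
Suppose that $\mu>1/2$. For every $k\ge1$ and every bounded continuous $f:\R^k\to\R$,
\[
\frac1{\mathcal N}\sum_{i=1}^{\mathcal N}f\Bigl(\frac{g_{i+1}}{g_i},\dots,\frac{g_{i+k}}{g_i}\Bigr)\longrightarrow\E f\Bigl(\frac{\gamma_1}{\gamma_0},\dots,\frac{\gamma_k}{\gamma_0}\Bigr)
\]
in probability. Terms with $g_i=0$ may be given any bounded value.
\end{theorem}

\begin{theorem}[Nonergodic delocalization]\label{thm:vec}
Suppose that $\mu>1/2$ and fix $c>0$. With probability $1-o(1)$, all but $o(\mathcal N)$ of the indices $i\le\mathcal N$ satisfy
\[
N^{-\mu-c}\le\|\psi_i\|_\infty^2\le N^{-(2\mu-1)+c}.
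\]
\end{theorem}

The lower bound is the semilocalization of \cite{ADK20}. The upper bound says that no set of $N^{2\mu-1-2c}$ vertices carries a positive fraction of the mass of $\psi_i$.

\begin{remark}[Scope]
Theorem~\ref{thm:goe} is an average over eigenvalues, not a fixed-energy statement. The threshold $1/2$ and the exponent $2\mu-1$ are those predicted in \cite{T}. We do not prove their optimality, and we do not treat $\mu\le1/2$.
\end{remark}

Section~\ref{sec:def} collects definitions and the two main external inputs, and outlines the argument. Theorem~\ref{thm:vec} is proved in Section~\ref{sec:deloc}. The matrix $S$ is constructed in Section~\ref{sec:dual} and analysed in Sections~\ref{sec:ibp} and~\ref{sec:sum}. Theorem~\ref{thm:goe} is proved in Section~\ref{sec:goe}.

\section{Basic definitions and overview of proof}\label{sec:def}

\subsection{Basic definitions}

From now on $\mu>1/2$. Put $h=d^{-1/2}$, $\alpha_x=(\deg x)/d$, and $n=\E\mathcal N$. We write $e_x$ for the standard basis vectors and $1_T$ for the coordinate projection onto $T\subset[N]$. For $z=E+\ii\eta$, let $G=G(z)=(H-z)^{-1}$, with rows $G_x$, and let $|G|=|H-z|^{-1}$. Set
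\[
W_x=\im G_{xx}=\eta\|G_x\|^2 .
\]
Let $m(z)$ be the Stieltjes transform of the semicircle law, so that $m(E_*)=-(\alpha_*-1)^{-1/2}$. We often use the following \emph{monotonicity}: $\eta W_x$ increases in $\eta$ and $W_x/\eta$ decreases in $\eta$. The same holds for the Stieltjes transform of any positive measure.

Choose $\kappa>0$ small, depending on $b$ and $E_*$, and define
\[
\eps=\kappa^4,\qquad \kk=N^{\kappa^3},\qquad \qq=N^{\kappa^2},\qquad \ell=N^{-\kappa},\qquad \tau=\ell^6 .
\]
We write $X\prec Y$ for $|X|\lesssim\kk^CY$, or for the corresponding inequality between positive matrices. The exponents $C$ in $\kk^C$ and $\qq^C$ are absolute. Hence $\kk^C$ is negligible against $\qq^{1/4}$, and $\qq^C$ against $\ell^{-1/4}$. Since $d\to\infty$, we have $C^j=N^{o(1)}$ whenever $d^j\le N^2$.

The following standard facts hold with very high probability.
\begin{itemize}
\item[(F1)] All degrees are $O(d)$, and $\|H-\E H\|\lesssim1$ \cite[Theorem 5.2]{LR}. Hence the number of edges between two sets $T,T'$ is $d|T||T'|/N+O(\sqrt{d|T||T'|})$. For $\alpha$ near $\alpha_*$, the number of vertices with $\alpha_x\ge\alpha$ is $N^{1-b(\alpha\log\alpha-\alpha+1)+o(1)}$. At most $N^{1-c}$ vertices have degree below $d/2$.
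\item[(F2)] Let $T$ be independent of the edges at $x$. If $|T|\le N^{1-c}$, then $x$ has $O(1)$ neighbours in $T$. If $|T|=o(N)$, then it has $o(d)$ neighbours in $T$.
\item[(F3)] Let $\phi$ be fixed, continuous, and vanishing at infinity. For all but $o(N)$ vertices $y$, the entry $\phi(H)_{yy}$ is within $o(1)$ of the semicircle average of $\phi$.
\end{itemize}
Here (F2) is a binomial tail bound. The statement (F3) in expectation is the global semicircle law. It concentrates by McDiarmid's inequality, because changing the edges at one vertex changes $\sum_y|G_{yy}-m|$ by $O(1/\eta)$.

Our first input is the approximate block diagonalization of \cite[Proposition 3.1, Lemmas 3.8 and 3.11, Proposition 3.12]{ADK20}, which is also recalled in \cite[Section 6.1]{ADK21}.

\begin{proposition}[\cite{ADK20}]\label{prop:adk}
With very high probability there are a set $\mathcal U=\{x:\alpha_x\ge2+o(1)\}$ and orthonormal vectors $\mathbf v_\pm(x)$, $x\in\mathcal U$, such that
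\[
H-\E H=\sum_{x\in\mathcal U}\sum_\pm\pm\Lambda(\alpha_x)\mathbf v_\pm(x)\mathbf v_\pm(x)^*+H'+o(1)
\]
in operator norm. Here $H'$ acts on the orthogonal complement of these vectors, and $\|H'\|\le2+o(1)$. The supports for different $x$ are disjoint and have total size $o(N)$. The vector $\mathbf v_+(x)$ vanishes on $\mathcal U\setminus\{x\}$. For $\alpha_x$ bounded away from $2$, its squared entry at $x$ is $\frac{\alpha_x-2}{2(\alpha_x-1)}+o(1)$.
\end{proposition}

The set of hubs $\V$, fixed in Section~\ref{sec:dual}, satisfies
\begin{equation}\label{eq:V}
\{x:\alpha_x\ge\alpha_*-\delta\}\subset\V\subset\{x:\alpha_x\ge\alpha_*-3\delta\}.
\end{equation}
The constant $\delta>0$ is so small that $|\V|\le N^{\mu+\eps/2}$. Put
\[
I=[E_*-\delta^3,E_*+\delta^3],\qquad c_*=\frac{\alpha_*-2}{2(\alpha_*-1)},\qquad u(z)=\sum_{a\in\V}W_a(z).
\]

\begin{lemma}\label{lem:hub}
The following hold with very high probability.
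\begin{itemize}
\item[(i)] If $\|\psi\|=1$ and $\|(H-E_*)\psi\|\le t\le\delta^3$, then $\|1_\V\psi\|^2=c_*+O(\sqrt t)+o(1)$. In particular, $I$ contains at most $|\V|$ eigenvalues.
\item[(ii)] We have $n=N^{\mu+o(1)}$ and $\mathcal N=(1+o(1))n$. There is a sequence $\delta_N\to0$, with $\delta_N\ge1/\log N$, such that $o(n)$ eigenvalues exceed $E_*+\delta_N$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $\mathbf e$ be the normalized constant vector and $\xi=\sqrt d\,\langle\mathbf e,\psi\rangle$. By (F1), $\xi=O(1)$, and
\[
(H-\E H-E_*)\psi=-\xi\mathbf e+O(t)+o(1).
\]
The vector $\mathbf e$ is almost orthogonal to the span of the $\mathbf v_\pm(x)$. Projecting onto the complement gives
\[
\langle\mathbf e,\psi\rangle=\xi\langle\mathbf e,(E_*-H')^{-1}\mathbf e\rangle+O(t)+o(1).
\]
The left side is $O(h)$, so $\xi=O(t)+o(1)$. Thus $\psi$ is within $O(\sqrt t)+o(1)$ of the span of those $\mathbf v_+(x)$ with $|\Lambda(\alpha_x)-E_*|\le\sqrt t$. This proves (i). Part (ii) follows from Proposition~\ref{prop:adk} and (F1). For the concentration of $\mathcal N$, interlacing and McDiarmid's inequality give $|\mathcal N-n|\le N^{1/2+\eps}$.
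\end{proof}

Let $\chi:\R\to[0,1]$ be smooth, supported in $I$, and equal to $1$ on the middle half of $I$. For $z$ near $E_*$ we split the resolvent as $G=\chi(H)G+\phi_z(H)$, where $\phi_z(\lambda)=(1-\chi(\lambda))/(\lambda-z)$ is bounded. For $|E-E_*|\le\delta^3/4$ and $\eta\le\delta^3$, Lemma~\ref{lem:hub}(i) gives
\begin{equation}\label{eq:hubmass}
\sum_xW_x\lesssim u(z)+N\eta,\qquad \Tr 1_I(H)|G|\lesssim\log N\sup_{\eta\le y\le\delta^3}u(E+\ii y).
\end{equation}

Our second input is the following theorem. We extend Nevanlinna functions to the lower half-plane by $s(\bar w)=\overline{s(w)}$.

\begin{proposition}[{\cite[Theorem 1.5]{BH}}]\label{prop:bh}
Let $s$ be a random Nevanlinna function, with finite moments of all orders, whose representing measure is a locally finite sum of unit point masses. Suppose that for all $k\ge0$ and all nonreal $w,w_1,\dots,w_k$, the function $F=\prod_js(w_j)$ satisfies
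\[
\E\Bigl[\bigl(s(w)^2+s'(w)+1\bigr)F+2\sum_j\frac{\partial F}{\partial s(w_j)}\,\partial_{w_j}\frac{s(w)-s(w_j)}{w-w_j}\Bigr]=0 .
\]
Then the poles of $s$ form the $\mathrm{Sine}_1$ process of intensity $1/\pi$.
\end{proposition}

\subsection{Overview of proof}

\paragraph{Delocalization.}
Large entries of the resolvent propagate outwards from the hubs. At each step they lose a factor $d$ in squared size and reach $d$ times as many vertices. Hence $W_y\ge N^{-1-o(1)}u$ for almost all $y$. A hub sees these vertices as its neighbours, so its resonance has width at least $N^{-1-o(1)}u$. This proves Theorem~\ref{thm:vec}. It also shows that the resolvent is of moderate size on a set $L$ of vertices far from all hubs.

\paragraph{Dual vectors.}
By the eigenvalue equation, the value of an eigenvector at a hub is an explicit linear combination of its values on two distant spheres, which lie mostly in $L$. Resampling edges inside $L$ therefore perturbs the hubs in all matrix directions. Summing these edges with the coefficients of the linear combinations gives the matrix $S$.

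\paragraph{Integration by parts.}
Let $R$ be the resolvent restricted to the hubs. Then $\Tr SR$ behaves like $(\Tr R)^2+\Tr R^2$, exactly as for a Gaussian matrix. Adding an edge also shifts the energies of nearby hubs, and these shifts are not small. They cancel after averaging over the other endpoint of the edge and over the energy.

\paragraph{Sum rule.}
Two further integrations by parts express the local variance of the numbers $\langle\psi_i,S\psi_i\rangle$ through $\re\Tr R^2$. This function integrates to zero over the energy, by analyticity. So these numbers are locally constant, which closes the loop equations. The error terms in the integration by parts contain the factor $N/n^2$, and this is the main place where $\mu>1/2$ is used. No regularity of the density of states is needed as an input.

\section{Delocalization -- proof of Theorem \ref{thm:vec}}\label{sec:deloc}

Put $c_0=(1-\mu)/4$ and $\eta_{\min}=N^{-1+c_0+20\eps}$. Let $\mathbf D$ be the set of $z=E+\ii\eta$ with $|E-E_*|\le\delta^3/4$ and $\eta_{\min}\le\eta\le\delta^3$.

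\begin{proposition}\label{prop:deloc}
With very high probability, the following hold for all $z\in\mathbf D$ and all $\V$ satisfying \eqref{eq:V}.
\begin{itemize}
\item[(i)] $u(z)\le N^{1-c_0}$.
\item[(ii)] If $\eta u(z)\ge N^{20\eps}$, then $\max_{a\in\V}W_a\le N^{1+\eps}/u(z)$.
\item[(iii)] $W_x\le(C/d)^{\dist(x,\V)}\max_{a\in\V}W_a+N^{2\eps}$ for all $x$.
\end{itemize}
\end{proposition}

Fix a vertex $x$. Let $M$ be the resolvent of $H$ with $x$ removed, and let $\bb$ be the indicator vector of the neighbours of $x$. Schur's formula gives, for $y\ne x$,
\begin{equation}\label{eq:schur}
G_y=M_y-h(M\bb)_yG_x,\qquad G_{yy}=M_{yy}+h^2(M\bb)_y^2G_{xx},
\end{equation}
and
\[
\Gamma_x:=\im(-1/G_{xx})=\eta+h^2\eta\|M\bb\|^2,\qquad W_x=|G_{xx}|^2\Gamma_x\le1/\Gamma_x .
\]
For $y\sim x$ put $\zeta_y=(M\bb)_y-M_{yy}$. Put also $\wh W=N^{-1}(\sum_yW_y+1/\eta)$. The next lemma is in the spirit of the typical vertices of \cite{ADK20}.

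\begin{lemma}\label{lem:star}
With very high probability, the following holds for all $x$ and all $z\in\mathbf D$ such that $u(E+\ii y)\le2N^{1-c_0}$ for all $y\ge\eta$. All but $O(1)$ neighbours $y$ of $x$ satisfy
\begin{equation}\label{eq:good}
|M_{yy}|\lesssim1,\qquad\im M_{yy}\lesssim N^\eps\wh W,\qquad|\zeta_y|^2\le N^{4\eps}\frac{\Gamma_x+\wh W}{N\eta}.
\end{equation}
All but $o(d)$ of them satisfy in addition $M_{yy}=m(z)+o(1)$ and $\deg y\ge d/2$.
\end{lemma}

\begin{proof}
By a union bound and continuity we may fix $x$ and $z$. The neighbours of $x$ are independent of $M$. By interlacing, $\wh W$ is comparable to its analogue for $M$, which we use in this proof. By \eqref{eq:hubmass} and interlacing, the diagonal entries of the part of $M$ cut off by $\chi$ have absolute sum at most $N^{1-c_0/2}$. The remaining part is bounded and is covered by (F3). Thus (F2) gives all claims except the bound on $\zeta_y$.

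Put $r^2=N^\eps\wh W/\eta$, and call $y$ light if $\|M_y\|\le r$. All but $O(1)$ neighbours are light. Condition on the degree, list the neighbours in random order, and condition on all but the first $k$ of them, $y_1,\dots,y_k$. Let $\xi$ be the sum of the rows $M_y$ of the others. Define a graph on $\{0,\dots,k\}$ as follows. Join $i$ to $0$ if $|\xi(y_i)|>N^{\eps-1/2}\|\xi\|$. Join $i$ to $j$ if $y_i,y_j$ are light and $|M_{y_iy_j}|>N^{\eps-1/2}r$.

A vector has at most $N^{1-2\eps}$ entries exceeding $N^{\eps-1/2}$ times its norm. So a given forest with $j$ edges is present with probability $O(N^{-2\eps j})$. Hence, outside probability $O(N^{-\eps k})$, some $i\ge1$ is isolated. If all $y_j$ are light and $i$ is isolated, then $|\zeta_{y_i}|\lesssim N^{\eps-1/2}(\|M\bb\|+r)$, which implies the bound in \eqref{eq:good}. A union bound over the $(Cd)^k$ choices of $k$ neighbours, with $k$ large, concludes the proof.
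\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:deloc}]
We first prove (iii) and (ii) under the hypothesis of Lemma~\ref{lem:star}.

\emph{Proof of (iii).} Let $x\notin\V$ with $W_x\ge1$. Then $\Gamma_x\le1$, so $\zeta_y=o(1)$ for the set $T$ of neighbours satisfying \eqref{eq:good}. Insert \eqref{eq:schur} for $y\in T$ into $h\sum_{y\sim x}G_y-zG_x=e_x$. This gives
\[
\Bigl(z+h^2\sum_{y\in T}(M\bb)_y\Bigr)G_x=h\sum_{y\in T}M_y+h\sum_{y\sim x,\,y\notin T}G_y-e_x .
\]
The coefficient on the left is $z+\alpha_xm(z)+o(1)$. It is bounded away from zero, because $E_*+\alpha_*m(E_*)=0$ and $\alpha_x<\alpha_*-\delta$. Hence
\[
W_x\le(C/d)\max_{y\sim x}W_y+N^{2\eps}/4\qquad(x\notin\V),
\]
and (iii) follows by iteration.

\emph{Proof of (ii).} If $u\le N\eta$, use $W_a\le1/\eta$. Otherwise $\eta=o(1)$, $\wh W\asymp u/N$ by \eqref{eq:hubmass}, and $K:=N\eta\wh W\ge N^{20\eps}$. Fix a constant $C_1$ such that $|G_{xx}|\le C_1$ for all but $N^{1-c_0/2}$ vertices, which is possible by \eqref{eq:hubmass}. We claim the following.

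\smallskip
\noindent$(*)$ \emph{Suppose that $W_x\ge N^{2\eps}\wh W$, or that $W_x\ge N^{-\eps}\wh W$ and $|G_{xx}|\le C_1$. Then all but $o(d)$ neighbours $y$ of $x$ satisfy $W_y\gtrsim W_x/d$.}
\smallskip

In both cases $\Gamma_x\le N^\eps/\wh W$, so $|\zeta_y|^2\lesssim N^{5\eps}/K$. Thus $(M\bb)_y=m(E_*)+O(\delta^3)+o(1)$ for all but $o(d)$ neighbours. In the first case, $(*)$ follows from the first identity of \eqref{eq:schur}, since $\im M_{yy}\ll W_x/d$. In the second case, \eqref{eq:good} gives $|\zeta_yG_{xx}|\lesssim N^{3\eps}K^{-1/2}W_x$. The second identity of \eqref{eq:schur} then gives
\[
W_y\ge(1-Ch^2)\im M_{yy}+ch^2W_x .
\]
This proves $(*)$.

By dyadic pigeonholing there are $T_0\subset\V$ and $w_0$ such that $W_a\ge w_0$ on $T_0$ and $w_0|T_0|\gtrsim u/\log N$. Suppose that $T_j$ consists of vertices of degree at least $d/2$ with $W_x\ge w_j$, and that $w_j|T_j|\ge N^{-o(1)}u$. Then $w_j\ge N^{-\eps}\wh W$. If $w_j<N^{2\eps}\wh W$, then $|T_j|\ge N^{1-3\eps}$, and we may discard the vertices with $|G_{xx}|>C_1$. So $(*)$ applies. By the edge count in (F1), the neighbours it provides form a set $T_{j+1}$ with
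\[
|T_{j+1}|\gtrsim\min(d|T_j|,N),\qquad w_{j+1}\asymp w_j/d .
\]
After $O(\log N/\log d)$ steps we reach a set of size $\gtrsim N$, having lost a total factor $N^{o(1)}$. Apply $(*)$ once more. The vertices that are not reached receive $o(dN)$ edges from this set, so by (F1) there are $o(N)$ of them. Therefore
\[
W_y\ge N^{-o(1)}\wh W\quad\text{for all but $o(N)$ vertices $y$.}
\]

Now let $x\in\V$. Since $\sum_y|G_{yy}-M_{yy}|\le1/\eta$, the same lower bound holds for $\im M_{yy}$. By (F2), some neighbour $y$ satisfies both \eqref{eq:good} and $\im M_{yy}\ge N^{-\eps/2}\wh W$. If $\Gamma_x\le\wh W$, then $|\zeta_y|\lesssim N^{2\eps}K^{-1/2}\wh W\ll\im M_{yy}$. By Cauchy--Schwarz,
\[
\tfrac12\im M_{yy}\le\im(M\bb)_y\le\sqrt{\im M_{yy}}\sqrt{d\,\Gamma_x}.
\]
In either case $\Gamma_x\ge N^{-2\eps/3}\wh W$. Since $W_x\le1/\Gamma_x$, we obtain (ii).

\emph{Proof of (i).} The bound holds at $\eta=\delta^3$. Decrease $\eta$ continuously. At the first height where $u=N^{1-c_0}$, the hypothesis of Lemma~\ref{lem:star} holds and $\eta u\ge N^{20\eps}$. Summing (ii) over $\V$ gives $u^2\le N^{1+\mu+2\eps}$, a contradiction.
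\end{proof}

We shall use the following elementary observation several times. Let $\pi'$ be a finite positive measure, let $y>0$, and let $t>0$. Cutting $\R$ into intervals of length $y$ and using Lemma~\ref{lem:hub}(i), we find
\begin{equation}\label{eq:cover}
\#\bigl\{i:\lambda_i\in[E_*,E_*+\delta_N],\ y\,u(\lambda_i+\ii y)\le t\,\pi'([\lambda_i-y,\lambda_i+y])\bigr\}\lesssim t\,\pi'(\R).
\end{equation}

\begin{proof}[Proof of Theorem \ref{thm:vec}]
The lower bound follows from Lemma~\ref{lem:hub}. For the upper bound, take $y=N^{30\eps}/n$, and apply \eqref{eq:cover} with $\pi'$ equal to $n$ times Lebesgue measure on $I$. All but $o(n)$ indices satisfy $u(\lambda_i+\ii y)\ge N^{-\eps}n$. For these, Proposition~\ref{prop:deloc} gives
\[
\psi_i(x)^2\le yW_x(\lambda_i+\ii y)\lesssim N^{1+32\eps}/n^2 .
\]
Since $\eps$ can be taken arbitrarily small, the proof is complete.
\end{proof}

\section{Dual vectors}\label{sec:dual}

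Delete each edge of $\GG$ independently with probability $\tau$. Call the resulting graph $\GG_0$, and write $H=H_0+H_1$ accordingly. Then $\GG_0$ is an Erd\H{o}s--R\'enyi graph of expected degree $(1-\tau)d$, so Section~\ref{sec:def} applies to it. Given $\GG_0$, each of its non-edges belongs to $\GG$ independently with some probability $p\asymp\tau d/N$. In particular,
\begin{equation}\label{eq:H1}
\E[\|H_1\mathbf v\|^2\mid\GG_0]\lesssim\tau\|\mathbf v\|^2
\end{equation}
for every $\GG_0$-measurable vector $\mathbf v$. Let $\V$ be the set of vertices of $\GG_0$-degree at least $(\alpha_*-2\delta)d$. It satisfies \eqref{eq:V} with very high probability.

Cover $[E_*,E_*+\delta_N]$ by consecutive disjoint intervals $J\subset[E_*,\infty)$ of length $\ell$. Let $E_J$ be the centre of $J$, and let $J^+$ be the concentric interval of length $2\ell$. We first select the hubs that are resonant with $J$.

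\begin{lemma}\label{lem:A}
There are $\GG_0$-measurable sets $\A_J\subset\V$ with the following properties.
\begin{itemize}
\item[(i)] With $\fa_J=\max(|\A_J|,n\ell)$, we have $\sum_J\fa_J\le N^{4\eps}n$ with very high probability.
\item[(ii)] For $a\in\A_J$, the ball of $\GG_0$ of radius $k+1$ around $a$ is a tree whenever $d^k\le N/(n\ell)$.
\item[(iii)] Uniformly in $0<y\le\ell$, we have $\E\sum_J\sum_{a\in\V\setminus\A_J}\int_{J^+}W_a(E+\ii y)\,\dd E=o(n)$.
\end{itemize}
\end{lemma}

\begin{proof}
Let $G^0$ be the resolvent of $H_0$ and $z_J=E_J+\ii\ell$. For a hub $a$, let $\bb$ indicate its neighbours in $\GG_0$, and let $\Pi$ be the spectral projection onto $I$ of $H_0$ with $a$ removed. Call $a$ regular if its ball in (ii) is a tree and $h^2\langle\bb,\Pi\bb\rangle\le\ell^2$.

Given the degree of $a$, its neighbours are uniform and independent of $\Pi$, which has rank at most $N^{\mu+\eps}$. The ball has size at most $N^{1/2-c}$, since $\mu>1/2$. So a hub is irregular with probability at most $N^{-c}$, with $c$ independent of $\kappa$. Hence the expected number of irregular hubs is $o(n)$.

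Let $\A_J$ consist of the regular hubs with $\ell|G^0_{aa}(z_J)|\ge N^{-2\eps}$. Since $\sum_J\ell|G^0_{aa}(z_J)|\lesssim\log N$, we get (i).

The integral in (iii) is $O(\ell W_a(z_J))$, and its sum over $J$ is $O(1)$. So irregular hubs contribute $o(n)$. By \eqref{eq:H1} and the resolvent identity, replacing $G$ by $G^0$ costs $O(\sqrt\tau/\ell^2)$ per hub. For a regular hub, Schur's formula gives $\im G^0_{aa}(z_J)\lesssim\ell|G^0_{aa}(z_J)|^2$. The sum of $\ell\im G^0_{aa}(z_J)$ over those $J$ with $a\notin\A_J$ is therefore $O(N^{-2\eps}\log N)$. As $|\V|\le N^\eps n$, this proves (iii).
\end{proof}

From now on we write $\A=\A_J$ and $\fa=\fa_J$. Let $j_0$ be the largest integer with $nd^{j_0}\le N/\qq$, and set
\[
L=\{x:\dist_\GG(x,\V)>j_0\}.
\]
By (F1), $|L^c|\prec N/\qq$. Let $\mathcal F$ be generated by $\GG_0$, by $L$, and by the edges of $\GG$ that are not contained in $L$. The set $L$ is determined by $\GG_0$ and the edges meeting $L^c$. Therefore, given $\mathcal F$, the non-edges of $\GG_0$ inside $L$ still belong to $\GG$ independently with probability $p$.

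The next lemma propagates the eigenvalue equation outwards along a tree, an idea related to that of Brooks and Lindenstrauss \cite{BL}.

\begin{lemma}\label{lem:dual}
For each $J$ there are matrices $U,\Xi,Z$, whose columns vanish outside $\A$, such that $U$ is $\mathcal F$-measurable and
\begin{equation}\label{eq:dual}
U=1_\A+(H-E_J)\Xi+Z .
\end{equation}
With very high probability they have the following properties.
\begin{itemize}
\item[(i)] The row $U_x$ vanishes for $x\notin L$. Each row has at most $\qq$ nonzero entries, and each entry has square $\prec\fa/N$.
\item[(ii)] $\|U\|+\|\Xi\|\prec1$.
\end{itemize}
Moreover, $\E\sum_J\|Z\|_\HS^2\prec\qq^{-1/2}n$.
\end{lemma}

\begin{proof}
We work in $\GG_0$. Let $k$ be the largest integer with $\fa d^k\le N$, and root the ball of radius $k+1$ at $a\in\A$. Call a child $w$ usable if $w$ and all its children have degree at least $d/2$. By (F1) and (F2), every vertex has at most $O(1)$ unusable children. For a vertex $y$ of depth less than $k$ and degree at least $d/2$, with set of usable children $T$, we have the identity
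\[
e_y=\frac1{h|T|}\sum_{w\in T}\Bigl((H_0-E_J)e_w+E_Je_w-h\sum_{w'\text{ child of }w}e_{w'}\Bigr).
\]
Apply it to $e_a$, and then, generation by generation, to every resulting term $e_y$ of depth less than $k$. By induction, the coefficients at depth $j$ are bounded by $(Ch)^j$. We obtain
\[
U^0=1_\A+(H_0-E_J)\Xi,
\]
where column $a$ of $U^0$ is supported at depths $k$ and $k+1$. Entrywise,
\[
|U^0|\le C^k(H_0^k+H_0^{k+1})1_\A,\qquad|\Xi|\le\sum_{j\le k}C^jH_0^j1_\A .
\]

Write $H_0=H''+\sqrt d\,\mathbf e\mathbf e^*$ with $\|H''\|\lesssim1$, where $\mathbf e$ is the normalized constant vector. Then
\[
H_0^j=(H'')^j+\sqrt d\sum_{i<j}H_0^{j-1-i}\mathbf e\mathbf e^*(H'')^i,\qquad\|(H'')^i\mathbf e\|_\infty\le(C\sqrt d)^iN^{-1/2}.
\]
Hence $\|H_0^j1_\A\|\le C^j(1+\sqrt{d^j|\A|/N})\le N^{o(1)}$ for $j\le k+1$. This gives (ii).

It also shows that the number $n_x$ of nonzero entries in row $x$ of $U^0$ satisfies $\sum_xn_x^2\le N^{o(1)}d^k|\A|\le N^{1+o(1)}$. Thus $T'=L^c\cup\{x:n_x>\qq\}$ has size $\prec N/\qq$. Set
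\[
U=U^0-1_{T'}U^0,\qquad Z=-H_1\Xi-1_{T'}U^0 .
\]
Then \eqref{eq:dual} and (i) hold. By Cauchy--Schwarz,
\[
\|1_{T'}U^0\|_\HS^2\prec\frac{\fa}{N}\sum_{x\in T'}n_x\prec\qq^{-1/2}\fa .
\]
The last claim follows from \eqref{eq:H1} and Lemma~\ref{lem:A}(i).
\end{proof}

Put $v^0_x=\phi_{E_J}(H_0)_{xx}$ and $\omega_{xy}=1-h^2v^0_xv^0_y$. We define the real symmetric matrix
\begin{equation}\label{eq:S}
S=-\frac1{ph}\sum_{(x,y)}(A_{xy}-p)\,\omega_{xy}\,U_xU_y^T,
\end{equation}
where the sum runs over ordered pairs of distinct vertices of $L$ that are not adjacent in $\GG_0$. It is supported on $\A\times\A$.

\section{Integration by parts}\label{sec:ibp}

We call the numbers $\kk^j\eta_{\min}\le\delta^3$, $j\ge0$, \emph{scales}. There are $O(1)$ of them. Fix a scale $\eta\le\kk^5/n$ and write $y_j=\kk^j\eta$. For $E\in J^+$ put $u_j=u(E+\ii y_j)$. Let $\vartheta_J:\R\to[0,1]$ be smooth, supported in $J^+$, equal to $1$ on $J$, with $|\vartheta_J'|\lesssim1/\ell$. The weight
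\[
\Theta=\vartheta_J(E)\,e^{-\Psi},\qquad
\Psi=\frac{\kk}{\eta u_1}+\sum_{j\ge1,\ y_j\le\ell}\frac{\fa}{\kk\ell u_j}+\sum_{j\ge1,\ y_j\le\delta^3}\frac{\eta u_j}{\kk^6},
\]
selects the energies at which the level spacing is $\eta$, up to powers of $\kk$. We average over the graph and the energy using
\[
\E_*[\,\cdot\,]=\frac1n\sum_J\int_{J^+}\E[\,\cdot\,]\,\dd E .
\]
Since $\Theta\le\eta u_1/\kk$, we have
\begin{equation}\label{eq:mass}
\E_*\Theta\lesssim N^\eps\eta/\kk .
\end{equation}

Let $R(z)$ be the $\V\times\V$ block of $G(z)$. Let $R_\A(z)$ be its $\A\times\A$ block, and let $s(z)=\Tr R_\A(z)$. A point $z$ is \emph{near} if $|z-E|\le\kk\eta$ and $|\im z|\ge\kk^{-8}\eta$. It is \emph{allowed} if it is near or equals $E\pm\ii y_j$ with $y_j\le\ell$. A \emph{test matrix} is $X=\Theta FY$, where $F$ and $Y$ are as follows.
\begin{itemize}
\item $F$ is a smooth function of finitely many variables $\eta s(z)$ with $z$ near. Its derivatives of order $j\ge0$ are $O(\kk^{C(1+j)})$ in a $\kk^{-C}$-neighbourhood of the values with size $\prec1$ and the correct sign of the imaginary part.
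\item $Y$ is a product of one, two, or three factors $\eta R_\A(z)$, or $Y=\eta^3R_1SR_2$, where each $R_i$ is $R_\A(z)$ or $\ell^{-1}1_\A$. The points $z$ are allowed.
\end{itemize}
Let $\partial_{aa'}$ be the derivation defined by
\[
\partial_{aa'}R(z)=R(z)(e_ae_{a'}^T+e_{a'}e_a^T)R(z),
\]
which treats $S$, and the $u_j$ with $y_j>\ell$, as constants. Put $\dv X=\sum_{a,a'\in\A}(\partial_{aa'}X)_{a'a}$. For a scalar $f$ put $\nabla f=(\partial_{aa'}f)_{a,a'\in\A}$.

\begin{proposition}\label{prop:ibp}
Uniformly over test matrices, which may depend on $J$ and $E$,
\[
\frac1n\sum_J\int_{J^+}\bigl|\E[\Tr SX-\dv X]\bigr|\,\dd E\prec\qq^{-1/4}.
\]
\end{proposition}

\begin{proof}
Write $\rho=1/\eta$. Conditioning on $\mathcal F$ in \eqref{eq:S} gives the exact identity
\begin{equation}\label{eq:mecke}
\E\Tr SX=-\frac1h\,\E\sum_{x\ne y,\ x\not\sim y}\omega_{xy}\,U_y^T(X^{xy}-X)U_x,
\end{equation}
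where $x,y\in L$ and $X^{xy}$ is evaluated on $\GG+xy$. Since $p$ is polynomial in $N$, we may assume that the estimates of the previous sections hold for $\GG$ and for all the graphs $\GG+xy$.

\emph{Step 1: a priori bounds.}
If $\Psi\le(\log N)^2$, then $y_ju_j\ge\kk^{3/2}$ for $j\ge1$. A real perturbation of $H$ of rank at most two changes $u_j$ by $O(1/y_j)$, and hence changes $\Psi$ by $o(1)$. We may therefore assume that $\Psi\le(\log N)^2$, as the other graphs contribute $O(N^{-10})$. By the definition of $\Psi$, monotonicity, \eqref{eq:hubmass}, and Proposition~\ref{prop:deloc}, every allowed $z$ satisfies
\begin{equation}\label{eq:apriori}
\Tr\chi(H)|G|+|\V|+\frac{\fa}{\ell}\prec\rho,\qquad|G|_{aa}\prec\frac{N\ell}{\fa}\ \ (a\in\V),\qquad|G|_{xx}\prec\qq\ \ (x\in L).
\end{equation}
For the second bound we used Proposition~\ref{prop:deloc}(ii) at the heights $y_j\le\ell$, and $W_a\le1/\ell$ above them. The third then follows from Proposition~\ref{prop:deloc}(iii) and $\fa\ge n\ell$. The same bounds hold for $\GG+xy$.

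On the space of hubs introduce the positive matrices
\[
B=\ell^{-1}+\sum_{j\ge0,\ y_j\le\ell}\im R(E+\ii y_j),\qquad D_z=(B^{-1}+|\im z|)^{1/2}.
\]
Then $\|B\|\prec\rho$ and $\int_{J^+}B\,\dd E\lesssim1$. With $G_0=G(E+\ii\eta)$, we have $|G(z)|\prec|G_0|$ for allowed $z$, and $1_\V|G_0|1_\V\prec B$. Put $\g_x=\g_x(z)=1_\V G(z)e_x$ and
\[
w_x=(\chi(H)|G_0|)_{xx}+\sum_z\|D_z\g_x(z)\|^2,\qquad\wt w_x=U_x^TBU_x,
\]
where the sum is over the finitely many points in $X$. We claim that
\begin{equation}\label{eq:w}
\sum_xw_x\prec\rho,\qquad w_x\prec\qq\ \ (x\in L),\qquad\sum_x\wt w_x\prec\rho,\qquad\wt w_x\prec\qq^2\ell .
\end{equation}
Indeed, $|G_0|^{1/2}1_\V B^{-1}1_\V|G_0|^{1/2}\prec\Pi$ for an orthogonal projection $\Pi$ of rank $|\V|$. So $\|B^{-1/2}\g_x\|^2\prec|G_0|_{xx}$, and the sum of these terms over $x$ is
\[
\prec\Tr\Pi|G_0|\lesssim\Tr\chi(H)|G_0|+|\V|\prec\rho .
\]
Also $|\im z|\|\g_x\|^2\le|W_x|$, and these terms sum to $|u(z)|\prec\rho$. The bounds on $\wt w_x$ follow from Lemma~\ref{lem:dual}, \eqref{eq:apriori}, and $\Tr1_\A B\prec\rho$.

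The outermost projections $1_\A$ in $X$ do not affect \eqref{eq:mecke}, so we drop them. We measure $X$ by $\|B^{-1/2}XB^{-1/2}\|$, and a perturbation $\delta R(z)$ by the trace norm of $D_z\,\delta R(z)\,D_z$. In particular $\g_x\g_y^T$ has size at most $\sqrt{w_xw_y}$. Put
\[
\Upsilon=1+\eta^2\|B^{1/2}SB^{1/2}\|_\HS,\qquad\mathcal X=\eta\,\Theta\Upsilon .
\]
As a function of the matrices $R(z)$, the test matrix and its first derivative are $\prec\mathcal X$. Its $j$-th derivative is $O(\qq^{C(1+j)}\mathcal X)$ in a $\qq^{-C}$-neighbourhood of any point that has size at most $\qq^{10}$ and comes from a real perturbation of $H$ of rank at most two.

Two dependencies of $X$ on the edge $xy$ can be ignored. First, the $u_j$ with $y_j>\ell$ change $\Psi$ by $O(\eta/\ell)$. As $\sum_{x,y}\sqrt{\wt w_x\wt w_y}\prec N\rho$, this contributes at most $\qq^C\mathcal X N/\ell$ to \eqref{eq:mecke}. Second, $S$ changes by $-\omega_{xy}(U_xU_y^T+U_yU_x^T)/(ph)$. This contributes at most $\qq^C\eta^3\Theta\rho^2N/\tau$. Since $N\eta^2\le N^{1-2\mu+o(1)}\kk^{10}$, both contributions are at most $\ell\mathcal X\rho^2$.

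\emph{Step 2: adding one edge.}
With $\Delta=(1+hG_{xy})^2-h^2G_{xx}G_{yy}$, the resolvent identity gives
\begin{equation}\label{eq:rank2}
R^{xy}=R-\frac{h(1+hG_{xy})(\g_x\g_y^T+\g_y\g_x^T)-h^2G_{yy}\g_x\g_x^T-h^2G_{xx}\g_y\g_y^T}{\Delta}.
\end{equation}
The reciprocal of $\Delta$ is the analogous determinant for removing $xy$ from $\GG+xy$. So \eqref{eq:apriori} gives $|\Delta|^{-1}\prec\qq^2$.

Put $v_y(z)=\phi_z(H)_{yy}$. Then $|G_{yy}(z)-v_y(z)|\prec w_y$. Divide the vertices into $O(1/\ell)$ classes by rounding $v_y(E_J)$ to a multiple $\bar v$ of $\ell$. Call a class admissible for $x$ if $|1-h^2\bar vG_{xx}(z)|\ge\qq^{-3}$ at all points $z$ in $X$. Let $\Phi_{xy}$ be the change of $X$ under
\begin{equation}\label{eq:kick}
R(z)\longmapsto R(z)+\frac{h^2v_y(z)}{1-h^2v_y(z)G_{xx}(z)}\,\g_x\g_x^T
\end{equation}
if the class of $y$ is admissible for $x$, and let $\Phi_{xy}=0$ otherwise. With $\bar v$ in place of $v_y(z)$, \eqref{eq:kick} is the real rank-one perturbation $-h^2\bar ve_xe_x^T$ of $H$. Moreover $v_y(z)=\bar v+O(\ell)$. So the smoothness bounds of Step~1 apply at \eqref{eq:kick}.

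Let $X'$ denote the derivative of $X$ at $R$. Put $\gamma_{xy}=\max_z|G_{xy}(z)|$ and $\delta_x=|v_x(E_J)-v^0_x|+\ell$. We claim that
\begin{equation}\label{eq:expand}
X^{xy}-X=\Phi_{xy}+\Phi_{yx}-\frac h{\omega_{xy}}X'[\g_x\g_y^T+\g_y\g_x^T]+O(\qq^C\mathcal X\,r_{xy}),
\end{equation}
where
\[
r_{xy}=w_xw_y+(w_x+w_y)\gamma_{xy}+\sqrt{w_xw_y}\,(w_x+w_y+\delta_x+\delta_y).
\]
To see this, suppose that $w_y\le w_x$, and put $t=\qq^{-C'}$ with $C'$ large.
\begin{itemize}
\item If $w_y+\gamma_{xy}\ge t$, all four explicit terms are $O(\qq^C\mathcal Xw_x)$, and $w_x\le r_{xy}/t$.
\item If $w_y+\gamma_{xy}<t\le w_x$, the class of $y$ is admissible for $x$, by the lower bound on $|\Delta|$. Then \eqref{eq:rank2} differs from \eqref{eq:kick} by $O(\qq^C(\sqrt{w_xw_y}+w_x\gamma_{xy}))$. This bounds $X^{xy}-X-\Phi_{xy}$, as well as the other two terms, and $\sqrt{w_xw_y}\le r_{xy}/t$.
\item If $w_x,w_y,\gamma_{xy}$ are all below $t$, then \eqref{eq:rank2} is the sum of three small perturbations: \eqref{eq:kick}, its analogue at $y$, and $-h\omega_{xy}^{-1}(\g_x\g_y^T+\g_y\g_x^T)$. The error in this decomposition is $O(\qq^Cr_{xy})$. Taylor expansion gives \eqref{eq:expand}, since the second-order terms not contained in $\Phi_{xy}$ or $\Phi_{yx}$ are of the same size.
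\end{itemize}

\emph{Step 3: the remainder.}
We have $\sum_y\gamma_{xy}^2\prec\qq\rho$ for $x\in L$. So \eqref{eq:w} and Cauchy--Schwarz give
\[
\sum_{x,y}\sqrt{\wt w_x\wt w_y}\;r_{xy}\le\qq^C\rho^2\Bigl(\sqrt\ell+\Bigl(\eta\sum_x\wt w_x\delta_x^2\Bigr)^{1/2}\Bigr).
\]
The three explicit terms on the right of \eqref{eq:expand} may be summed over all pairs. Indeed, the pairs with $x=y$ or $x\sim y$ contribute at most $\qq^C\mathcal X\rho$.

\emph{Step 4: the terms $\Phi$.}
Let $\mathcal M$ be the span of the vectors that vanish outside one class and are, on that class, polynomials in $v_y^0$ and the derivatives $\partial_z^jv_y(E_J)$. Here both $j$ and the degree are at most a large constant depending on $\kappa$. The space $\mathcal M$ has dimension $O(1/\ell)$ and does not depend on $E$.

Fix $x$. On each admissible class, Taylor expand $y\mapsto\omega_{xy}\Phi_{xy}$ in the variables $v_y(z)-\bar v=O(\ell)$, up to an error $N^{-10}$. The coefficients of order $j$ are $O(\qq^{C(1+j)}\mathcal Xw_x)$. The monomials of order $j$ have norm $O(\ell^j\sqrt N)$. Expanding $v_y(z)$ around $E_J$ shows that they belong to $\mathcal M$ up to negligible errors. With $\Pi_{\mathcal M}$ the projection onto $\mathcal M$ and $\mathfrak m=\|B^{1/2}U^T\Pi_{\mathcal M}\|_\HS^2$, we obtain
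\[
\Bigl|\sum_{x,y}\omega_{xy}U_y^T\Phi_{xy}U_x\Bigr|\le\qq^C\mathcal X\rho\,\ell^{-1}\sqrt{N\mathfrak m}+O(N^{-5}).
\]
The sum with $\Phi_{yx}$ is bounded in the same way.

\emph{Step 5: the main term.}
It remains to consider $\sum_{x,y}U_y^TX'[\g_x\g_y^T+\g_y\g_x^T]U_x$. This is a sum of bilinear expressions in the matrices
\[
\sum_x\g_x(z)U_x^T=1_\V G(z)U .
\]
If $U$ is replaced by $1_\A$, it equals $\dv X$. Each expression is $\prec\mathcal X$ times a product of two trace norms $\|D_z1_\V G(z)UB^{1/2}\|_1$. By \eqref{eq:w} these norms are $\prec\rho$, both for $U$ and for $1_\A$. By \eqref{eq:dual},
\[
1_\V G(z)(U-1_\A)=1_\V\Xi+(z-E_J)1_\V G(z)\Xi+1_\V G(z)Z .
\]
We have $\|D_z\|^2\lesssim\ell$, $\|\Xi\|_\HS^2\prec\fa\prec\ell\rho$, and $\|D_z1_\V G\|_\HS^2+\|1_\A B^{1/2}\|_\HS^2\prec\rho$. Hence the corresponding trace norm of this difference is $\prec\ell\rho+\sqrt\rho\,\|ZB^{1/2}\|_\HS$.

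\emph{Step 6: conclusion.}
Collecting the estimates, we have
\begin{equation}\label{eq:pointwise}
\bigl|\E[\Tr SX-\dv X]\bigr|\prec\rho\,\E[\Theta\Upsilon\mathfrak e]+N^{-4},
\end{equation}
where
\[
\mathfrak e^2=\eta\|ZB^{1/2}\|_\HS^2+\qq^C\Bigl(\ell+\eta\sum_x\wt w_x\delta_x^2+\frac{N\eta^2\mathfrak m}{\ell^2}\Bigr).
\]
We integrate over $E$ using $\int_{J^+}B\,\dd E\lesssim1$.
\begin{itemize}
\item The first term is controlled by the last claim of Lemma~\ref{lem:dual}.
\item We have $\int\wt w_x\,\dd E\prec\qq\fa/N$. Also $\sum_x\delta_x^2\lesssim N\ell^2+\|H_1\|_\HS^2\lesssim N\ell^2$, because $\phi_{E_J}$ is Lipschitz.
\item We have $\int\mathfrak m\,\dd E\prec1/\ell$, so the last term contributes at most $\qq^CN\eta/(n\ell^4)$ to $\rho\,\E_*[\Theta\mathfrak e^2]$.
\end{itemize}
Together with \eqref{eq:mass} and $\mu>1/2$, this gives $\rho\,\E_*[\Theta\mathfrak e^2]\prec\qq^{-1/2}$.

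Finally, apply \eqref{eq:pointwise} to $X=\Theta\eta^31_\A BSB1_\A$, which is a finite linear combination of test matrices. Here $\Tr SX=\rho\Theta(\Upsilon-1)^2$, while Step~5 shows that $\dv X\prec\rho\Theta\Upsilon$. By Cauchy--Schwarz and \eqref{eq:mass}, we get $\rho\,\E_*[\Theta\Upsilon^2]\prec1$. One more application of Cauchy--Schwarz in \eqref{eq:pointwise} proves the proposition.
\end{proof}

\section{The sum rule}\label{sec:sum}

We keep the scale $\eta$ fixed, and set
\[
z_0=E+\ii\eta,\qquad s_0=s(z_0),\qquad\sigma=\im s_0,\qquad\beta=2\re s_0,\qquad\wt S=S-\beta1_\A .
\]
Put $P=\im R_\A(z_0)$ and
\[
\mathcal Y=\Tr\wt SP\wt SP=\sum_{i,j}\frac{\eta^2\langle\psi_i,\wt S\psi_j\rangle^2}{|\lambda_i-z_0|^2|\lambda_j-z_0|^2}.
\]

\begin{proposition}\label{prop:que}
With $\sigma_-=\sqrt\kk/\eta$, we have $\E_*\bigl[\eta\,\Theta\,\mathcal Y/(\sigma+\sigma_-)^2\bigr]\le\kk^{-1/3}$.
\end{proposition}

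\begin{proof}
In this proof $R=R_\A(z_0)$ and $f=\eta\Theta/(\sigma+\sigma_-)^2$. By Proposition~\ref{prop:ibp}, inside $\E_*$ we may replace $\Tr\wt SX$ by $\dv X-\beta\Tr X$, at a cost $\prec\qq^{-1/4}$.

We have $\|R\|\le1/\eta$ and $\|R\|_\HS^2\le\sigma/\eta$. So a product of $l\ge2$ factors $R$ or $\bar R$ has trace norm at most $\sigma/\eta^{l-1}$. Moreover $\|\nabla s_0\|\le2/\eta^2$. Since we may assume that $\Psi\le(\log N)^2$, we also have $\|\nabla f\|\lesssim f/\eta$.

Let $R_1,R_2\in\{R,\bar R\}$ have traces $s_1,s_2$. For $X=fR_1\wt SR_2$, the definition of $\dv$ gives
\begin{align*}
\dv X-\beta\Tr X={}&f(s_1+s_2-\beta)\Tr\wt SR_2R_1+f\Tr\wt S(R_2R_1^2+R_2^2R_1)\\
&+\Tr(R_1\wt SR_2\nabla f)-f\Tr(R_1R_2\nabla\beta).
\end{align*}
Take the linear combination that gives $X=fP\wt SP$. The factor $s_1+s_2-\beta$ vanishes unless $R_1=R_2$. So the first terms add up to
\[
-\tfrac12\re\bigl(2\ii\sigma f\Tr\wt SR^2\bigr).
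\]
The third terms add up to $\Tr(P\wt SP\nabla f)$, which is at most
\[
\sqrt{\mathcal Y}\,\|\nabla f\|\,\|P\|_\HS\le\tfrac12f\mathcal Y+Cf\sigma/\eta^3 .
\]
The fourth terms are $O(f\sigma/\eta^3)$.

We integrate by parts again in the first and second terms. For $Y=R_1\cdots R_l$ with $l\in\{2,3\}$ and a scalar $f'$,
\[
\dv(f'Y)-\beta f'\Tr Y=f'(s_1+s_l-\beta)\Tr Y+O\Bigl(\frac{|f'|\sigma}{\eta^l}+\frac{\|\nabla f'\|\sigma}{\eta^{l-1}}+1_{l=3}\frac{|f'|\sigma^2}{\eta^2}\Bigr),
\]
and $|s_1+s_l-\beta|\le2\sigma$. We use this with $f'=\sigma f$ for $l=2$, and with $f'=f$ for $l=3$. All terms but one are $O(f\sigma(\sigma+1/\eta)/\eta^2)=O(\sigma/\sqrt\kk)$. By Lemma~\ref{lem:A}(i), $\E_*\sigma\lesssim N^{4\eps}$. Thus
\[
\tfrac12\E_*[f\mathcal Y]\le2\E_*[f\sigma^2\re\Tr R^2]+O(N^{4\eps}\kk^{-1/2}).
\]
Replacing $f\sigma^2$ by $\eta\Theta$ costs $O(\sigma_-\E_*\Theta)=O(N^\eps\kk^{-1/2})$, by \eqref{eq:mass}.

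It remains to bound $\int\Theta(E)\,\varphi(E+\ii\eta)\,\dd E$, where $\varphi(z)=\Tr R_\A(z)^2$. The function $\varphi$ is holomorphic, and $\int|\varphi(E+\ii y)|\,\dd E\le\pi|\A|/y$. Since $|\partial_Eu_j|\le u_j/y_j$, we have $|\partial_E\Theta|\lesssim1/(\kk\eta)$. By the Cauchy--Riemann equations,
\[
\frac{\dd}{\dd y}\int\Theta(E)\varphi(E+\ii y)\,\dd E=-\ii\int\partial_E\Theta(E)\,\varphi(E+\ii y)\,\dd E .
\]
Integrating from $y=\eta$ to $y=\kk\eta$ shows that our integral is $O(|\A|\log N/(\kk\eta))$. Summing over $J$ with Lemma~\ref{lem:A}(i) finishes the proof.
\end{proof}

\section{Eigenvalue process -- proof of Theorem \ref{thm:goe}}\label{sec:goe}

\subsection{Choice of scale}

\begin{lemma}\label{lem:typical}
The expected number of indices $i\le\mathcal N$ without the following property is $o(n)$. There are an interval $J\ni\lambda_i$ and a scale $\eta\le\kk^5/n$ such that, for all $E\in J$ with $|E-\lambda_i|\le\eta$, we have $\Theta\ge1/2$ and $\kk^2\le\eta\sigma\le\kk^6$.
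\end{lemma}

\begin{proof}
For each scale $y\le\ell$, apply \eqref{eq:cover} to the following three kinds of measures:
\begin{itemize}
\item the measure with density $u(E+\ii y')$, for a scale $y'\ge y$;
\item the measure with density $\sum_J1_{J^+}\fa_J/\ell$;
\item the measure with density $\sum_J1_{J^+}\sum_{a\in\V\setminus\A_J}W_a(E+\ii y)$.
\end{itemize}
The first two have mass $O(N^{4\eps}n)$, and the third has expected mass $o(n)$, by Lemma~\ref{lem:A}. Write $u(y)=u(\lambda_i+\ii y)$. For all but $o(n)$ indices in expectation, and all such $y$ and $y'$, we obtain
\[
u(y)\ge N^{-5\eps}\max\bigl(u(y'),\fa/\ell\bigr),\qquad\im s(\lambda_i+\ii y)\ge u(y)/2 .
\]
The function $yu(y)$ is increasing. It is at most $N^{20\eps}$ at $\eta_{\min}$, by Proposition~\ref{prop:deloc}(i), and it is at least $N^{-5\eps}ny$ at the scales $y\le\ell$. Let $\eta$ be the smallest scale with $\eta u(\eta)\ge\kk^3$. Then $\eta\le\kk^5/n$. By minimality $u(\eta/\kk)\le\kk^4/\eta$, so $u(y')\le\kk^5/\eta$ for all scales $y'\ge\eta$. By monotonicity, $u(\kk\eta)\ge\kk^2/\eta$. Hence $\Psi=o(1)$ at $E=\lambda_i$. Moving $E$ by at most $\eta$ changes $\sigma$ and each $u_j$ by a bounded factor.
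\end{proof}

\subsection{Loop equations}

Fix a constant $T\ge2$. Let $p_\eta(t)=\eta/(\pi(t^2+\eta^2))$. Let $\theta:\R\to[0,1]$ be smooth, supported in $[1/4,4]$, and equal to $1$ on $[1/2,2]$. For $t\in\R$ and a dyadic number $\varrho\in[\kk/\eta,\kk^7/\eta]$, define the microscopic variables
\[
z(w)=E+t+\frac{c_*w}\varrho,\qquad\wh s(w)=\frac{s(z(w))-\re s_0}\varrho,\qquad\wh\sigma=\frac\sigma\varrho,\qquad x_i=\frac{\varrho(\lambda_i-E-t)}{c_*}.
\]
We integrate functions $\Omega$ of these variables against the measure
\[
\nu_N(\Omega)=\frac1n\sum_{\eta,\varrho,J}\int_J\dd E\int_{|t|\le T\eta}\dd t\,p_\eta(t)\,\E\bigl[\Theta\,\theta(\wh\sigma)\,\varrho\,\Omega\bigr],
\]
where $\eta$ runs over the scales $\eta\le\kk^5/n$.

By Proposition~\ref{prop:deloc}(i), at most $CN^{1/2}$ eigenvalues lie within $N^{-1/2}$ of $E_*$. Hence $\int_{E_*}^\infty u(E+\ii\eta)\,\dd E\lesssim n$, and so $\nu_N(1)\lesssim1$ uniformly in $T$. By the semigroup property of $p_\eta$, the Stieltjes transform $\varphi$ of any positive measure satisfies $\int p_\eta(t)|\im\varphi(z(w))|\,\dd t\lesssim\im\varphi(z_0)$. With Lemma~\ref{lem:A}(iii), this gives, for nonreal $w$,
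\begin{equation}\label{eq:first}
\nu_N\Bigl(\frac{|u(z(w))|}\varrho\Bigr)\lesssim1,\qquad\nu_N\Bigl(\frac{|u(z(w))-\im s(z(w))|}\varrho\Bigr)=o(1).
\end{equation}
The same bounds hold with $z_0$ in place of $z(w)$.

\begin{lemma}\label{lem:loop}
Let $F$ be a smooth function of $\wh\sigma$ and of $\wh s(w_1),\dots,\wh s(w_k)$, bounded with all its derivatives. Conjugate values are included among the variables by using conjugate points. Write $R_w=R_\A(z(w))/\varrho$. Then, for nonreal $w$,
\begin{equation}\label{eq:loop}
\nu_N\Bigl(\bigl(\wh s(w)^2+\wh\sigma^2+\Tr R_w^2\bigr)F+2\sum_j\frac{\partial F}{\partial\wh s(w_j)}\Tr R_wR_{w_j}^2\Bigr)=o(1).
\end{equation}
\end{lemma}

\begin{proof}
Put $b_i=\langle\psi_i,\wt S\psi_i\rangle$ and $Q(z)=\Tr\wt SR_\A(z)=\sum_ib_i/(\lambda_i-z)$. Let $Q_{\mathrm{lin}}$ be the affine function that agrees with $Q$ at $z_0$ and $\bar z_0$. Then
\[
Q(z)-Q_{\mathrm{lin}}(z)=\sum_ib_i\frac{(z-z_0)(z-\bar z_0)}{(\lambda_i-z)|\lambda_i-z_0|^2}.
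\]
Take $z=z(w)$ and integrate over $|t|\le T\eta$. By Cauchy--Schwarz and the diagonal terms of $\mathcal Y$,
\[
\int p_\eta(t)|Q-Q_{\mathrm{lin}}|\,\dd t\lesssim\log N\sum_i\frac{\eta^2|b_i|}{|\lambda_i-z_0|^3}\le\log N\,\sqrt{\eta\mathcal Y}\,\sqrt{\im\Tr G(z_0)} .
\]
By \eqref{eq:hubmass}, $\E_*\im\Tr G(z_0)\lesssim N^\eps$. Proposition~\ref{prop:que} therefore gives
\begin{equation}\label{eq:lin}
\nu_N\bigl(|Q-Q_{\mathrm{lin}}|/\varrho^2\bigr)=o(1).
\end{equation}

Put $f=\Theta\,\theta(\wh\sigma)F$. For $z\in\{z(w),z_0,\bar z_0\}$, apply Proposition~\ref{prop:ibp} to $X=fR_\A(z)/\varrho$. It allows us to replace $fQ(z)$ by
\[
f\bigl(s(z)^2-\beta s(z)+\Tr R_\A(z)^2\bigr)+\Tr\bigl(R_\A(z)\nabla f\bigr).
\]
We have $\|R_\A(z_0)\|_\HS\lesssim\varrho\kk^{-1/2}$ and $\|R_\A(z(w))\|_\HS^2\lesssim\varrho|u(z(w))|$. The parts of $\nabla f$ that come from $s_0$ and from the $u_j$ have Hilbert--Schmidt norm $O(\varrho/\kk)$. By \eqref{eq:first}, these parts contribute $o(1)$. So do the last two terms at $z_0$ and $\bar z_0$. The remaining part of $\nabla f$ at $z(w)$ gives the sum in \eqref{eq:loop}.

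At both $z_0$ and $\bar z_0$ we have $s^2-\beta s=-|s_0|^2$. The coefficients of the affine interpolation are deterministic and bounded, so $Q_{\mathrm{lin}}$ may be replaced by $-|s_0|^2$. Since $s^2-\beta s+|s_0|^2=(s-\re s_0)^2+\sigma^2$, the claim follows from \eqref{eq:lin}.
\end{proof}

\begin{proposition}\label{prop:limit}
The laws of $(\wh\sigma,\sum_i\delta_{x_i})$ under $\nu_N$ are tight, for the vague topology. Under every nonzero subsequential limit $\nu$, conditionally on $\wh\sigma$, the point process is $\mathrm{Sine}_1$ of intensity $\wh\sigma/\pi$.
\end{proposition}

\begin{proof}
Let $\xi=\wh s(\ii)$. For $K\ge1$ and an integer $j\ge0$, apply \eqref{eq:loop} with $w=\ii$ and
\[
F=\bar\xi^2|\xi|^{2j}(1+|\xi|^2/K)^{-j-2}.
\]
The traces in \eqref{eq:loop} are $O(|\xi|)$. By Young's inequality,
\[
\limsup_{N\to\infty}\nu_N\bigl(|\xi|^{2j+4}(1+|\xi|^2/K)^{-j-2}\bigr)\le C_j
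\]
uniformly in $K$. Thus $\wh s$ is tight as a random Nevanlinna function, and its subsequential limits have finite moments of all orders.

Let $\Pi$ be the spectral projection of $H$ onto $[E_*-2\delta_N,E_*+2\delta_N]$. By Lemma~\ref{lem:hub}(i),
\begin{equation}\label{eq:const}
\|\Pi(1_\V-c_*)\Pi\|=o(1).
\end{equation}
The representing measure of $\wh s$ gives weight $\|1_\A\psi_i\|^2/c_*$ to $x_i$. By \eqref{eq:const} and \eqref{eq:first}, it has the same vague limit as $\sum_i\delta_{x_i}$.

Next, for $z=z(w)$ and $z'=z(w')$, write
\[
R_\A(z)R_\A(z')-c_*1_\A G(z)G(z')1_\A=1_\A G(z)\bigl((1_\V-c_*)-1_{\V\setminus\A}\bigr)G(z')1_\A .
\]
Use \eqref{eq:const} on the range of $\Pi$, and $\|(1-\Pi)G\|\lesssim\log N$ on its complement. With \eqref{eq:first}, we find that the trace norm of the right side is $o(\varrho^2)$ in $L^1(\nu_N)$, locally uniformly in $w$ and $w'$. By Cauchy's formula the same holds for its derivatives in $w'$. Therefore, in $L^1(\nu_N)$,
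\[
\Tr R_w^2-\wh s\,'(w)\to0,\qquad\Tr R_wR_{w'}^2-\partial_{w'}\frac{\wh s(w)-\wh s(w')}{w-w'}\to0 .
\]
We may now pass to the limit in \eqref{eq:loop} for compactly supported $F$. The moment bounds extend the limiting identity to products of values of $\wh s$, multiplied by a smooth function of $\wh\sigma$. Hence, conditionally on $\wh\sigma$, the function $w\mapsto\wh s(w/\wh\sigma)/\wh\sigma$ satisfies the hypotheses of Proposition~\ref{prop:bh}.
\end{proof}

\subsection{Conclusion}

\begin{proof}[Proof of Theorem \ref{thm:goe}]
Let $f_i$ be the $i$-th summand in the theorem, and let $f_\infty$ be the claimed limit. Fix $c>0$ and an integer $K$. Call an index $i$ \emph{good} if
\[
\Bigl|\frac1K\sum_{j=i}^{i+K-1}f_j-f_\infty\Bigr|<c,
\]
and \emph{bad} otherwise. The $\mathrm{Sine}_1$ process is simple, and it is ergodic, being a Pfaffian process with decaying correlations. So the Palm probability $\pi_K$ that a point is bad tends to $0$ as $K\to\infty$. It does not depend on the intensity.

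Pass to a subsequence along which the laws in Proposition~\ref{prop:limit} converge. The number of good points in $(0,1)$ is lower semicontinuous at simple configurations that are unbounded in both directions. Hence
\begin{equation}\label{eq:goodcount}
\liminf_{N\to\infty}\nu_N\bigl(\#\{i\text{ good}:x_i\in(0,1)\}\bigr)\ge(1-\pi_K)\,\nu(\wh\sigma/\pi).
\end{equation}

On the other hand, $x_i\in(0,1)$ for $t$ in an interval of length $c_*/\varrho$ ending at $\lambda_i-E$. So
\begin{equation}\label{eq:tint}
\varrho\int_{|t|\le T\eta}p_\eta(t)\,1_{x_i\in(0,1)}\,\dd t\le(1+o(1))\,c_*\,p_\eta(\lambda_i-E),
\end{equation}
with asymptotic equality if $|\lambda_i-E|\le\eta$. Only eigenvalues equal to $E_*+o(1)$ contribute. By \eqref{eq:const}, the sum of the right side over these eigenvalues is at most $(1+o(1))u(z_0)/\pi$. We also have $\int_{|t|\le T\eta}p_\eta=1-O(1/T)$. With \eqref{eq:first} at $z_0$, we obtain
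\[
\limsup_{N\to\infty}\nu_N\bigl(\#\{i:x_i\in(0,1)\}\bigr)\le\nu(\wh\sigma/\pi)+O(1/T).
\]
Subtracting \eqref{eq:goodcount} gives
\[
\limsup_{N\to\infty}\nu_N\bigl(\#\{i\text{ bad}:x_i\in(0,1)\}\bigr)\lesssim\pi_K+1/T,
\]
with a constant independent of $K$ and $T$.

By the equality case of \eqref{eq:tint}, each bad index with the property in Lemma~\ref{lem:typical} contributes at least a constant times $1/n$ to the left side. Letting $T\to\infty$, we conclude that
\[
\limsup_{N\to\infty}\frac1n\,\E\,\#\{i\le\mathcal N:i\text{ bad}\}\lesssim\pi_K .
\]
The average of the $f_i$ over $i\le\mathcal N$ differs from the average of the block averages by $O(K/\mathcal N)$. Therefore
\[
\limsup_{N\to\infty}\E\Bigl|\frac1{\mathcal N}\sum_{i\le\mathcal N}f_i-f_\infty\Bigr|\le c+C\pi_K .
\]
Letting $K\to\infty$ and then $c\to0$ completes the proof.
\end{proof}

\end{document}
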